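\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}
\newtheorem{corintro}[theointro]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\M}{\mathscr{M}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\Pc}{Pc}

\begin{document}

\title{On the Dehn function of Kac--Moody groups over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Kac--Moody group over a finite field of order at least $4$ is known to be finitely presented when its Weyl group $W$ is $2$--spherical. We determine its Dehn function whenever $W$ is irreducible, infinite and not affine: it is exponential, whatever the dimension of the flats in the associated buildings. This applies in particular to the finitely presented simple groups of Caprace and R\'emy. The same method shows that a Kac--Moody group over a finite field is never finitely presented if $W$ is not $2$--spherical, confirming a conjecture studied by Abramenko and Gates.
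\end{abstract}

\maketitle

\section*{Introduction}

Let $\Gamma$ be a split Kac--Moody group over a finite field $\Fq$, in the sense of Tits \cite{Ti87}, and let $(W,S)$ be its Weyl group. Then $\Gamma$ acts properly on a product $X_+\times X_-$ of two locally finite CAT(0) buildings, and for large $q$ it is a non-uniform lattice in the automorphism group of this product. It has much in common with arithmetic lattices of higher rank. For instance it is undistorted in $X_+\times X_-$, by a theorem of Caprace and R\'emy \cite{CR10}. By a theorem of Abramenko and M\"uhlherr \cite{AM97}, it is finitely presented if $q\geq 4$ and $W$ is \textbf{$2$--spherical}, which means that $st$ has finite order for all $s,t\in S$. This raises the following problem:

\smallskip
\emph{When $\Gamma$ is finitely presented, what is its Dehn function?}

\smallskip
For a non-uniform irreducible lattice in a semisimple Lie group, the answer depends on the maximal dimension of a flat:
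\begin{itemize}
\item In rank $2$ the Dehn function is exponential, see \cite{Ep92} and \cite{LP96}. The same holds for $\mathrm{PSL}_2(\mathbb{Z}[1/p])$, see \cite{Ta03}.
\item In rank at least $3$ it is quadratic, see \cite{LY21}.
\end{itemize}
Caprace and Haglund \cite{CH09} proved that the maximal dimension of a flat in $X_\pm$ is the maximal rank of a free abelian subgroup of $W$. In type $E_{10}$, say, $X_+\times X_-$ contains flats of dimension $16$, and the analogy suggests a quadratic Dehn function. The following result shows that the analogy is misleading. We say that $W$ is \textbf{indefinite} if it is irreducible, infinite and not affine.

\begin{theointro}\label{thmA}
Let $\Gamma$ be a split Kac--Moody group over $\Fq$ whose Weyl group $W$ is indefinite.
\begin{itemize}
\item[(i)] If $\Gamma$ is finitely presented, then its Dehn function is at least exponential.
\item[(ii)] If $W$ is $2$--spherical, and if $q\geq 4$ or the diagram is simply laced, then the Dehn function of $\Gamma$ is exponential.
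\end{itemize}
\end{theointro}

To our knowledge, the Dehn function had not been determined for any Kac--Moody group of indefinite type.

It has been conjectured that $2$--sphericity is necessary for finite presentability. In type $\tilde A_1$ this goes back to Stuhler \cite{St80}, and Abramenko and Gates \cite{AG} proved it for a large class of diagrams. The loops used for Theorem~\ref{thmA} give the general case.

\begin{theointro}\label{thmB}
A split Kac--Moody group over a finite field whose Weyl group is not $2$--spherical is not finitely presented.
\end{theointro}

\begin{corintro}\label{corC}
Assume that $W$ is indefinite and that $q\geq\max(4,|S|)$. Let $\Lambda$ be the simple group obtained by dividing $[\Gamma,\Gamma]$ by its centre. If $W$ is $2$--spherical, then $\Lambda$ is finitely presented and its Dehn function is exponential. Otherwise $\Lambda$ is not finitely presented.
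\end{corintro}

\begin{proof}
Simplicity is proved in \cite{CR09}. The subgroup $[\Gamma,\Gamma]$ has finite index and finite centre, so $\Lambda$ is quasi-isometric to $\Gamma$. Now apply Theorems~\ref{thmA} and~\ref{thmB}.
\end{proof}

For large $q$ the finitely presented groups in Corollary~\ref{corC} have property (T), by \cite{DJ02}. Finitely presented simple groups with at least exponential Dehn function were first exhibited by Zaremsky \cite{Za}, among R\"over--Nekrashevych groups.

Two cases are not settled here. For $2$--spherical affine $W$ we only obtain an exponential upper bound, which is not expected to be sharp. For $q\leq 3$ and $2$--spherical diagrams with multiple bonds, our upper bound may not apply.

\smallskip
The proof of the lower bound rests on the idea with which Caprace and Haglund analyse the walls of a flat \cite[\S\S 3--4]{CH09}. Two walls which cross in the middle of a large grid of walls are either perpendicular or part of a Euclidean triangle subgroup. In \cite{CH09} this produces abelian subgroups. We use it to show that, if $W$ is indefinite, every large grid is essentially confined to a \emph{proper} parabolic subgroup, so that triangles become slim once proper residues are given diameter $1$. On the other hand, moving inside one proper residue has little effect on the codistance between $X_+$ and $X_-$, measured in the same way. Thus the flats of $X_\pm$ are of no use for filling loops, and $\Gamma$ behaves like a lattice in a product of two hyperbolic spaces.

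Several ingredients have precedents. Proposition~\ref{prop:grid} is a variant of the Grid Lemma of Caprace and Przytycki \cite[Lemma~2.8]{CM13}. Hyperbolic spaces attached to arbitrary Coxeter groups have recently been constructed by Cashen, Chu and Tao \cite{CCTa,CCTb}. Proposition~\ref{prop:slim} is in the same spirit, and we give a direct proof. Our loops are modelled on the cycles used for arithmetic groups in \cite{Ep92} and \cite{BW07}, and the reason why they are hard to fill is the one found by Brady and Farb \cite{BF98} for products of hyperbolic planes.

\smallskip
Section~\ref{sec:prelim} fixes notation and describes the setting of twin buildings, in which all proofs take place.

In Section~\ref{sec:grid} we apply the Euclidean triangle lemma to grids of walls.

In Section~\ref{sec:slim} we deduce that triangles in $W$ are slim relative to proper residues.

In Section~\ref{sec:lower} we construct loops of large area, and prove Theorems~\ref{thmA}(i) and~\ref{thmB}.

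Section~\ref{sec:upper} contains the upper bound needed for Theorem~\ref{thmA}(ii).

\section{Preliminaries}\label{sec:prelim}

\subsection*{Walls}
Let $(W,S)$ be a Coxeter system with $S$ finite, and let $\Sigma$ be its Davis complex, which is CAT(0). We identify the chambers of $\Sigma$ with the elements of $W$, so that galleries are edge paths in the Cayley graph. We write $r_m$ for the reflection in a wall $m$, and $\M(x,y)$ for the set of walls separating the chambers $x$ and $y$. A gallery is minimal if and only if it crosses no wall twice. The set of chambers lying on minimal galleries from $x$ to $y$ is denoted by $[x,y]$.

Two walls \textbf{cross} if they are distinct and meet. Equivalently, each of the four intersections of their half-spaces contains a chamber. A \textbf{chain} is a sequence of walls bounding strictly nested half-spaces. By \cite[Lemma~3]{NR03} there is a constant $D$ such that any set of pairwise crossing walls has at most $D$ elements.

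Each wall corresponds to a pair $\pm\alpha$ of roots of norm $1$ for the standard bilinear form. The complex $\Sigma$ embeds equivariantly in the Tits cone, so the position of a point with respect to the wall is given by the sign of $\alpha$ at that point. Two walls cross if and only if their roots satisfy $|(\alpha,\beta)|<1$. The values taken by $(\alpha,\beta)$ in that case form a finite set $\mathcal F$, since $W$ has finitely many conjugacy classes of finite subgroups.

The smallest parabolic subgroup containing a set $Q\subset W$ is denoted by $\Pc(Q)$. For a set of walls $A$ we put $W(A)=\langle r_m\mid m\in A\rangle$ and $\Pc(A)=\Pc(W(A))$. A \textbf{Euclidean triangle subgroup} is a reflection subgroup of irreducible affine type and rank $3$. For $J\subset S$, let $J^\perp$ be the set of elements of $S\setminus J$ commuting with all of $J$.

\begin{lem}\label{lem:Pc}
Let $Q$ and $Q'$ be infinite irreducible reflection subgroups of $W$.
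\begin{itemize}
\item[(i)] $\Pc(Q)$ is infinite and irreducible. It is affine if $Q$ is a Euclidean triangle subgroup.
\item[(ii)] If $Q$ and $Q'$ commute, then either $\Pc(Q)$ and $\Pc(Q')$ commute, or they are equal and affine.
\item[(iii)] If $W_J$ is infinite and irreducible, its normalizer is $W_J\times W_{J^\perp}$.
\item[(iv)] If $W$ is infinite and irreducible, it is the parabolic closure of two reflections.
\end{itemize}
\end{lem}

\begin{proof}
For (i) and (ii) see \cite[Lemmas~2.1 and~2.3]{Ca09}. For (iii) and (iv) see \cite[Lemma~2.1 and Corollary~F]{CM13}.
\end{proof}

If $W$ is irreducible and $J\neq S$, the normalizer in (iii) is a proper parabolic subgroup.

\subsection*{Parabolic length}
Let $\J$ be a family of subsets of $S$ which covers $S$. The \textbf{parabolic length} $\|w\|$ is the word length of $w$ with respect to $\bigcup_{J\in\J}W_J$. By the deletion condition, $w$ has a \emph{reduced} expression made of $\|w\|$ blocks, each having all its letters in one member of $\J$. Except in Proposition~\ref{prop:area} and in the proof of Theorem~\ref{thmB}, the family $\J$ will consist of all proper subsets of $S$.

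\subsection*{Twin buildings}
Let $(X_+,X_-,\delta^*)$ be a thick twin building of type $(W,S)$ with finite panels. We regard $X_\pm$ as sets of chambers, with Weyl distance $\delta$ and gallery distance $d$. The \textbf{height} of $(x,y)\in X_+\times X_-$ is $h(x,y)=\ell(\delta^*(x,y))$, and $(x,y)$ is an \textbf{opposite pair} if its height is $0$. We use the following facts from \cite[\S5.8]{AB08}, in which $w=\delta^*(x,y)$. They remain valid with the roles of $X_+$ and $X_-$ exchanged, and with right instead of left multiplication.
\begin{itemize}
\item[(T1)] If $\delta(x,x')=s$, then $\delta^*(x',y)\in\{w,sw\}$. The value $sw$ is attained for some such $x'$.
\item[(T2)] If $\delta(x,x')=s$ and $\ell(sw)<\ell(w)$, then $\delta^*(x',y)=sw$.
\item[(T3)] Every spherical residue $R\subset X_+$ contains a chamber $p$ such that $h(x',y)=h(p,y)-d(p,x')$ for all $x'\in R$.
\end{itemize}

\emph{From now on, $\Gamma$ is any group acting on the twin building by type-preserving automorphisms, transitively on opposite pairs and with finite stabilizers of opposite pairs.} A split Kac--Moody group over $\Fq$ is an example, the stabilizer being the finite torus; see \cite[Chapter~8]{AB08}. The set $X_+\times X_-$ is given the structure of a product graph. It has bounded valency, and $\Gamma$ acts properly on it.

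A $2$--spherical twin building satisfies \textbf{condition (co)} if, in each residue of rank $2$, the chambers opposite to any given chamber form a gallery-connected set. For split Kac--Moody groups this fails only if a residue of type $B_2(2)$, $G_2(2)$ or $G_2(3)$ is present, see \cite{Br93} and \cite{Ab96}. So it holds under the hypotheses of Theorem~\ref{thmA}(ii).

Dehn functions are considered up to the usual equivalence, under which all functions $C^n$ with $C>1$ are identified.

\section{The Euclidean triangle lemma and grids of walls}\label{sec:grid}

In this section and the next one, $W$ is indefinite. The following result of Caprace \cite[Theorem~8]{Ca06} is the main tool of \cite{CH09}, where it appears as Lemma~3.1.

\begin{lem}\label{lem:triangle}
There is a constant $L=L(W,S)$ with the following property. Let $m_0,\dots,m_L$ be a chain, and let $\mu,\mu'$ be distinct walls which cross all the $m_i$ and satisfy $\emptyset\neq\mu\cap\mu'\subset m_0$. Then the reflections in $\mu,\mu',m_0,\dots,m_L$ generate a Euclidean triangle subgroup.
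\end{lem}

The lemma remains true for every larger value of $L$, and we fix $L\geq|\mathcal F|$.

\begin{lem}\label{lem:affine}
Let $P$ be an irreducible affine parabolic subgroup, and let $m_0,\dots,m_L$ be a chain whose reflections belong to $P$. If a wall $\mu$ crosses all the $m_i$, then $r_\mu$ normalizes $P$.
\end{lem}

\begin{proof}
We may assume that $P=W_J$. The form is positive semi-definite on the span of the simple roots $\alpha_s$ with $s\in J$. Its radical there is spanned by a vector $\eta$ all of whose coordinates in $J$ are positive. The walls $m_i$ are pairwise disjoint, so they have roots $\gamma+c_i\eta$ with pairwise distinct $c_i$.

Let $\beta$ be the positive root of $\mu$. The $L+1$ numbers $(\beta,\gamma)+c_i(\beta,\eta)$ belong to $\mathcal F$, so two of them agree, and $(\beta,\eta)=0$. Now $(\alpha_s,\eta)$ is zero for $s\in J\cup J^\perp$ and negative for all other $s$. Hence $\beta$ is supported on $J\cup J^\perp$, and $r_\mu\in W_J\times W_{J^\perp}$.
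\end{proof}

A set of walls is \textbf{aligned} if it is contained in some $\M(x,y)$. The \textbf{interior} $A^\circ$ of an aligned set $A$ consists of the middle terms of the chains of $2L+1$ walls contained in $A$. Clearly $A^\circ$ increases with $A$.

Order $A\subset\M(x,y)$ by inclusion of the half-spaces containing $y$. Incomparable walls cross, so antichains have at most $D$ elements. The walls with no chain of $L$ walls of $A$ strictly above them form a union of at most $L$ antichains, and likewise with ``below''. Therefore
\begin{equation}\label{eq:interior}
|A\setminus A^\circ|\leq 2LD .
\end{equation}
We put $K=(2L+1)D+1$. A \textbf{grid} is a pair $(A,B)$ of aligned sets such that each wall of $A$ crosses each wall of $B$.

\begin{prop}\label{prop:grid}
If $(A,B)$ is a grid with $|A|,|B|\geq K$, then $\Pc(A^\circ\cup B^\circ)\neq W$.
\end{prop}

\begin{proof}
Suppose first that $W(A^\circ)$ and $W(B^\circ)$ commute. By \eqref{eq:interior}, each of $A^\circ$ and $B^\circ$ has more than $D$ elements, and hence contains two disjoint walls. So $W(A^\circ)$ and $W(B^\circ)$ have infinite irreducible components $Q$ and $Q'$. As $W$ is not affine and centralizes no reflection, Lemma~\ref{lem:Pc}(ii) gives $\Pc(Q)\neq W$. Both $W(A^\circ)$ and $W(B^\circ)$ normalize $Q$. Hence they lie in the normalizer of $\Pc(Q)$, which is a proper parabolic subgroup by Lemma~\ref{lem:Pc}(i) and~(iii).

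Suppose now that $r_\mu$ and $r_\nu$ do not commute, for some $\mu\in A^\circ$ and $\nu\in B^\circ$. Choose chains $a_{-L},\dots,a_L$ in $A$ and $b_{-L},\dots,b_L$ in $B$ with $a_0=\mu$ and $b_0=\nu$. Let $\alpha,\beta$ be roots of $\mu,\nu$. The wall $\phi=r_\mu(\nu)$ has root $\beta-2(\alpha,\beta)\alpha$, where $(\alpha,\beta)\neq0$. Thus $\mu,\nu,\phi$ are distinct, and any two of them meet exactly in $\mu\cap\nu$.

Pick points $x_\pm\in\nu\cap a_{\pm L}$. The root $\beta$ vanishes at both, while $\alpha$ takes opposite signs. Hence $\phi$ separates $x_+$ from $x_-$, and must meet the connected set $a_L\cup b_L\cup a_{-L}$.
\begin{itemize}
\item If $\phi$ meets $a_{\pm L}$, it crosses all of $a_0,\dots,a_{\pm L}$. Lemma~\ref{lem:triangle} applies to this chain and the walls $\nu,\phi$.
\item If $\phi$ meets $b_L$, Lemma~\ref{lem:triangle} applies to the chain $b_0,\dots,b_L$ and the walls $\mu,\phi$.
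\end{itemize}
Exchange $A$ and $B$ if necessary. By Lemma~\ref{lem:Pc}(i), we obtain an irreducible affine parabolic subgroup $P$ containing $r_\mu$, $r_\nu$ and the reflections in a chain of $L+1$ walls of $A$.

By Lemma~\ref{lem:affine}, $W(B)$ normalizes $P$. By Lemma~\ref{lem:Pc}(iii), a reflection which normalizes $P$ either belongs to $P$ or centralizes it. The reflections in $b_1,\dots,b_L$ do not commute with $r_\nu\in P$, so they belong to $P$. A second application of Lemma~\ref{lem:affine} shows that $W(A)$ normalizes $P$. Since $W$ is not affine we have $P\neq W$, and the normalizer of $P$ is a proper parabolic subgroup.
\end{proof}

Call a set of walls \textbf{$c$--thin} if, after removing at most $c$ of its elements, its parabolic closure is proper. Proposition~\ref{prop:grid} and \eqref{eq:interior} immediately give:

\begin{cor}\label{cor:thin}
Let $(A,B)$ be a grid. Then one of $A$ and $B$ is $K$--thin. If $|A|=|B|$, then $A\cup B$ is $2K$--thin.\qed
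\end{cor}

\section{From grids to slim triangles}\label{sec:slim}

\begin{lem}\label{lem:thin}
If $\M(x,y)$ is $c$--thin, then $\|x\inv y\|\leq 2c+1$.
\end{lem}

\begin{proof}
The exceptional walls cut a minimal gallery from $x$ to $y$ into at most $c+1$ pieces. Suppose that a piece starts at $u$, and that $J$ is the set of letters in its type. The reflections in the walls it crosses generate $uW_Ju\inv$, so $J\neq S$. Thus each piece and each exceptional step has parabolic length at most $1$.
\end{proof}

\begin{lem}\label{lem:shuffle}
There is a constant $\kappa$ with the following property. Let a minimal gallery from $x$ to $y$ cross the walls $m_1,\dots,m_n$, in this order. Suppose that $\M(x,y)=E\sqcup E'$, where $E$ and $E'$ are $2K$--thin, and that $m_i$ crosses $m_j$ whenever $i<j$, $m_i\in E'$ and $m_j\in E$. Then $\|x\inv y\|\leq\kappa$.
\end{lem}

\begin{proof}
For $0\leq t\leq n$ put
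\[
A_t=E'\cap\{m_1,\dots,m_t\},\qquad B_t=E\cap\{m_{t+1},\dots,m_n\}.
\]
Each $(A_t,B_t)$ is a grid. The sets $A_t$ increase and the sets $B_t$ decrease. We partition $\{0,\dots,n\}$ into at most $2|S|+3$ intervals $[t,t']$, for each of which $\{m_{t+1},\dots,m_{t'}\}$ is $3K$--thin. By Lemma~\ref{lem:thin}, this proves the statement with $\kappa=(2|S|+3)(6K+2)$.

The times with $|A_t|<K$ form an initial interval, during which fewer than $K$ walls outside $E$ are crossed. The remaining times with $|B_t|<K$ form a final interval, during which fewer than $K$ walls outside $E'$ are crossed. Both intervals are as required.

At all other times, $A_t$ and $B_t$ both have at least $K$ elements. The parabolic subgroups $\Pc(A_t^\circ)$ increase and the $\Pc(B_t^\circ)$ decrease, so each of the two sequences changes at most $|S|$ times. These times therefore split into at most $2|S|+1$ intervals on which both sequences are constant. Let $[t,t']$ be one of them. The walls $m_{t+1},\dots,m_{t'}$ belong to $A_{t'}\cup B_t$. By \eqref{eq:interior}, all but at most $2K$ of them have their reflection in
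\[
\Pc(A_{t'}^\circ)\cup\Pc(B_t^\circ)=\Pc(A_t^\circ)\cup\Pc(B_t^\circ)\subset\Pc(A_t^\circ\cup B_t^\circ).
\]
The last subgroup is proper by Proposition~\ref{prop:grid}.
\end{proof}

\begin{prop}\label{prop:slim}
For all chambers $x,y,z$ and all $p\in[x,y]$, there is a chamber $u\in[x,z]\cup[z,y]$ with $\|p\inv u\|\leq\kappa$.
\end{prop}

\begin{proof}
Let $A=\M(p,x)\cap\M(p,z)$ and $B=\M(p,y)\cap\M(p,z)$. No wall separates $p$ from both $x$ and $y$. Hence, given a wall of $A$ and a wall of $B$, the chambers $p,x,y,z$ lie in four different quadrants, so that $(A,B)$ is a grid. By Corollary~\ref{cor:thin} and symmetry, we may assume that $A$ is $K$--thin.

Let $x=u_0,\dots,u_n=z$ be a minimal gallery, and put
\[
A_t=\M(x,u_t)\cap\M(p,z),\qquad B_t=\M(u_t,z)\cap\M(p,x).
\]
Then $\M(p,u_t)=A\sqcup A_t\sqcup B_t$. The pair $(A_t,B_t)$ is a grid, as one sees from the four chambers $p,x,z,u_t$. Each wall of $\M(x,z)$ separates $p$ from exactly one of $x$ and $z$. So $|A_t|-|B_t|$ increases by $1$ at each step, from a non-positive to a non-negative value. Choose $t$ with $|A_t|=|B_t|$. By Corollary~\ref{cor:thin}, the set $E'=A_t\cup B_t$ is $2K$--thin.

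Consider a minimal gallery from $p$ to $u_t$, and suppose that it crosses $\mu\in E'$ before $\nu\in A$. If $\mu$ and $\nu$ were disjoint, the half-space of $\nu$ not containing $p$ would lie in the half-space of $\mu$ not containing $p$. It contains $x$ and $z$, so we would have $\mu\in A$, which is false. Hence $\mu$ crosses $\nu$, and Lemma~\ref{lem:shuffle} with $E=A$ gives $\|p\inv u_t\|\leq\kappa$.
\end{proof}

\begin{cor}\label{cor:log}
Let $p\in[x,y]$. Every gallery from $x$ to $y$ of length at most $2^j$ contains a chamber $u$ with $\|p\inv u\|\leq j\kappa$.
\end{cor}

\begin{proof}
For $j=0$ we have $p\in\{x,y\}$. For $j>0$, apply Proposition~\ref{prop:slim} with $z$ a middle chamber of the gallery. Then apply the induction hypothesis to one of the two halves.
\end{proof}

\section{Loops of opposite pairs}\label{sec:lower}

In the next proposition, $W$ and $\J$ are arbitrary. Let $(s_1,\dots,s_n)$ be a reduced expression of an element $w$, and put
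\[
Y=\{u\in W\mid \|u\|>\|w\|/4\}.
\]
We say that the expression is \textbf{$N$--divergent} if every gallery contained in $Y$ which joins a chamber $s_2\cdots s_i$ to a chamber $s_1s_2\cdots s_j$, with $i,j\geq1$, has length at least $N$.

\begin{prop}\label{prop:area}
Assume that $\Gamma$ is finitely presented. Then $\Gamma$ has a finite presentation for which the following holds, for some constant $C$. If $\|w\|\geq C$, and if both $(s_1,\dots,s_n)$ and $(s_n,\dots,s_1)$ are $N$--divergent, then some relation of length $4n$ has area at least $N/C$.
\end{prop}

\begin{proof}
Fix an opposite pair $o$. Choose a finite presentation whose generators include all $g\in\Gamma$ with $d(o,go)\leq2$. We map the vertices of the Cayley complex to opposite pairs by $g\mapsto go$. Let $b$ bound the lengths of the relators, and also the diameters of the images of the vertex sets of $2$--cells. Put $k=\|w\|$, and assume that $k>4(b+2)$.

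\smallskip\noindent\emph{The loop.}
By (T1) there is a pair $(c_+,c_-)$ with $\delta^*(c_+,c_-)=w$. By thickness there are two galleries $\gamma_+^0,\gamma_+^1$ of type $(s_1,\dots,s_n)$ which start at $c_+$ and satisfy $\gamma^0_+(1)\neq\gamma^1_+(1)$. In the same way choose $\gamma_-^0,\gamma_-^1$ starting at $c_-$, of type $(s_n,\dots,s_1)$. By (T2), for $i,j\in\{0,1\}$ the pairs
\[
p_t^{ij}=\big(\gamma_+^i(t),\gamma_-^j(n-t)\big),\qquad 0\leq t\leq n,
\]
are all opposite. They form an arc from $(c_+,\gamma_-^j(n))$ to $(\gamma_+^i(n),c_-)$, with steps of length $2$. Run through the arc $00$ forwards, $01$ backwards, $11$ forwards and $10$ backwards. This is a closed sequence of opposite pairs. By transitivity it is the image of a loop $\lambda$ of length $4n$ in the Cayley graph.

\smallskip\noindent\emph{Two coordinates.}
Define $\rho_\pm:X_\pm\to W$ by $\rho_\pm(x)=\delta(\gamma^0_\pm(1),x)$. These maps do not increase gallery distances. For $t\geq1$ we have
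\[
\rho_+(\gamma_+^0(t))=s_2\cdots s_t,\qquad \rho_+(\gamma_+^1(t))=s_1s_2\cdots s_t,
\]
and similarly for $\rho_-$. We claim that
\begin{equation}\label{eq:far}
\|\rho_+(x)\|+\|\rho_-(y)\|\geq k-2\qquad\text{for every opposite pair }(x,y).
\end{equation}
Indeed, $\gamma_+^0(1)$ is joined to $x$ by a sequence of $\|\rho_+(x)\|$ residues with types in $\J$, and likewise for $y$. By (T1), moving inside a residue of type $J$ multiplies the codistance by an element of $W_J$. The codistance of $\gamma_+^0(1)$ and $\gamma_-^0(1)$ is $s_2\cdots s_{n-1}$, whose parabolic length is at least $k-2$. This proves \eqref{eq:far}. Consequently:
\begin{itemize}
\item[$(*)$] every opposite pair has a coordinate $x\in X_\pm$ such that $\rho_\pm$ maps the ball of radius $b+1$ about $x$ into $Y$.
\end{itemize}

For $u\in Y$, let $e(u)\in[0,\infty]$ be the least length of a gallery in $Y$ from $u$ to a chamber of the form $s_2\cdots s_i$. Put $f(u)=\min(1,e(u)/N)$ for $u\in Y$, and $f(u)=0$ otherwise. Set $f_+=f\circ\rho_+$, and define $f_-$ in the same way from the reversed word. The functions $f_\pm$ take values in $[0,1]$. They change by at most $1/N$ between adjacent chambers of $\rho_\pm\inv(Y)$. By $N$--divergence,
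\begin{equation}\label{eq:values}
f_\pm(\gamma^i_\pm(t))=i\qquad\text{whenever }\rho_\pm(\gamma_\pm^i(t))\in Y .
\end{equation}

\smallskip\noindent\emph{The area.}
View $f_+$ and $f_-$ as functions on the vertices of the Cayley complex. Define a $1$--cochain by
\[
\omega(g,g')=\tfrac12\big(f_+(g)+f_+(g')\big)\big(f_-(g')-f_-(g)\big).
\]
Adding a constant to $f_+$ does not change the sum of $\omega$ along a loop. Hence its sum around a $2$--cell is, in absolute value, at most $b$ times the product of the oscillations of $f_+$ and $f_-$ on that cell. By $(*)$ one of these oscillations is at most $b/N$, and the other is at most $1$. So the sum around each $2$--cell is at most $b^2/N$ in absolute value.

Consider now one step of the arc $ij$. By $(*)$ and \eqref{eq:values}, either $f_+=i$ at both of its ends, or $f_-=j$ at both of its ends. In either case, $\omega$ equals $i$ times the increment of $f_-$. The sum of $\omega$ along the arc is therefore $i\,(f_-(c_-)-j)$, and its sum along $\lambda$ is
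\[
0-0+(f_-(c_-)-1)-f_-(c_-)=-1 .
\]
Thus every van Kampen diagram for $\lambda$ has at least $N/b^2$ cells.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $s,t\in S$ be such that $st$ has infinite order, and take $\J=\{S\setminus\{s\},S\setminus\{t\}\}$. Then $W$ is the amalgamated product of $W_{S\setminus\{s\}}$ and $W_{S\setminus\{t\}}$ over $W_{S\setminus\{s,t\}}$. The element $w=(st)^ks$ has parabolic length $2k+1$, and its reduced expression is a palindrome.

Each chamber determines an edge of the Bass--Serre tree, and adjacent chambers determine edges with a common vertex. Let $v$ be the vertex $W_{S\setminus\{t\}}$. If $k\geq2$, no chamber of $Y$ determines an edge containing $v$. The chambers $tst\cdots$ and $sts\cdots$ determine edges on different sides of $v$, so no gallery in $Y$ joins them. Hence the expression is $N$--divergent for every $N$.

If $\Gamma$ were finitely presented, then for a fixed large $k$ Proposition~\ref{prop:area} would provide relations of length $4(2k+1)$ and of arbitrarily large area. This is absurd.
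\end{proof}

We return to the case where $W$ is indefinite and $\J$ consists of all proper subsets of $S$.

\begin{lem}\label{lem:word}
There is a constant $C'$ such that, for every $k\geq2$, some reduced word $(s_1,\dots,s_n)$ satisfies $n\leq C'k$ and $\|s_1\cdots s_n\|\geq k$, and is $2^{\lfloor k/4\kappa\rfloor}$--divergent together with its reverse.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:Pc}(iv) there are two reflections whose parabolic closure is $W$. They generate an infinite dihedral group. Its walls form a chain $(m_i)_{i\in\mathbb Z}$, and it is generated by the reflections in any two consecutive walls.

Suppose that two of the $m_i$ each separate some chambers of a given residue. Then two consecutive ones do, so the stabilizer of the residue contains the dihedral group and equals $W$. Thus a proper residue is cut by at most one $m_i$. It follows that $\|x\inv y\|$ is at least the number of walls $m_i$ in $\M(x,y)$.

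Take a shortest gallery $u_0,\dots,u_n$ among those which cross both $m_1$ and $m_k$, and let $(s_1,\dots,s_n)$ be its type. It is minimal, and we may assume that it crosses $m_1$ at its first step and $m_k$ at its last step. The dihedral group acts cofinitely on the chain, so $n\leq C'k$. We also have $\|s_1\cdots s_n\|\geq k$.

Translate so that $u_0=1$; then $r_{m_1}=s_1$. A gallery which starts at $u_n$ and crosses $m_1$ also crosses $m_k$, so it has length at least $n$. By reflection, the same holds for galleries starting at $s_1u_n$ and crossing $m_1$. Hence $d(s_1u_n,u_n)\geq 2n-1$, and the gallery
\[
s_1u_n,\ \dots,\ s_1u_1=1,\ u_1,\ \dots,\ u_n
\]
is minimal. In other words, $1\in[s_2\cdots s_i,\,s_1s_2\cdots s_j]$ for all $i,j\geq1$. By Corollary~\ref{cor:log}, a gallery between these two chambers of length at most $2^{\lfloor k/4\kappa\rfloor}$ contains a chamber of parabolic length at most $k/4$, so it leaves $Y$. Exchanging $m_1$ and $m_k$ gives the same conclusion for the reversed word.
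\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}(i)]
By Proposition~\ref{prop:area} and Lemma~\ref{lem:word}, for all large $k$ there is a relation of length at most $4C'k$ and of area at least $2^{\lfloor k/4\kappa\rfloor}/C$.
\end{proof}

\begin{rem}
The proof of Proposition~\ref{prop:area} bounds the $\ell^1$--norm of every real $2$--chain with boundary $\lambda$. Hence Theorem~\ref{thmA}(i) also holds for the homological Dehn function, and the groups in Theorem~\ref{thmB} are not of type $FP_2$.
\end{rem}

\section{Pushing discs towards opposite pairs}\label{sec:upper}

Theorem~\ref{thmA}(ii) follows from Theorem~\ref{thmA}(i) and the next result. Its first assertion recovers the finite presentability proved in \cite{AM97}.

\begin{thm}\label{thm:upper}
Assume that $W$ is $2$--spherical and that condition (co) holds. Then $\Gamma$ is finitely presented, and its Dehn function is at most exponential.
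\end{thm}

We shall lower the height of a disc one unit at a time. Its edges will be pushed down in the factor $X_+$, and its $2$--cells in the factor $X_-$. The first lemma takes care of the edges.

\begin{lem}\label{lem:edges}
For each $m$ there is a constant $C_m$ with the following property. If $d(x,x')\leq m$ and $h(x,y),h(x',y)\leq j$, then $x$ and $x'$ are joined by a gallery of length at most $C_m$ on which $h(\cdot,y)\leq j$.
\end{lem}

\begin{proof}
In this proof, height means $h(\cdot,y)$. Let $R$ be a residue of rank $2$, and let $p$ be as in (T3). The chambers of $R$ of height at most a given value form a gallery-connected set. Indeed each of them is joined to a chamber of $R$ opposite $p$ by a gallery of decreasing height, and (co) applies. The residues of rank $2$ have bounded cardinality.

Start with a minimal gallery from $x$ to $x'$. Its maximal height $H$ is at most $j+m$. Suppose that $H>j$. Replace each chamber $c$ of height $H$ by an $s$--adjacent chamber of height $H-1$, where $s$ is a left descent of $\delta^*(c,y)$ depending only on that element. By (T1), adjacent chambers of equal height have the same codistance from $y$. So any two consecutive chambers of the new sequence lie in a common residue of rank at most $2$, and can be joined there at height at most $H-1$. This lowers $H$ and multiplies the length by a bounded factor. At most $m$ rounds are needed.
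\end{proof}

When the $2$--cells are pushed in $X_-$, their boundaries must not rise by much. The next lemma ensures this. It is essential that the constant $D'$ does not depend on $R$ and $l$.

\begin{lem}\label{lem:cells}
There is a constant $D'$ such that, for all $R$ and $l$, there is an $h_0\geq1$ with the following property. If $h(x,y)\geq h_0$, then there is a gallery $y=y_0,\dots,y_l$ in $X_-$ such that
\[
h(x,y_i)=h(x,y)-i\qquad\text{and}\qquad h(x',y_i)\leq h(x',y)+D'
\]
for all $i\leq l$ and all $x'$ with $d(x,x')\leq R$.
\end{lem}

\begin{proof}
Let $D'$ bound the number of walls meeting a ball of radius $1$ in $\Sigma$. Call a wall \emph{near} if it separates $1$ from a chamber of length at most $R$. Near walls pass within a bounded distance $R'$ of the centre $x_0$ of the chamber $1$.

Let $w=\delta^*(x,y)$, and let $\sigma:[0,T]\to\Sigma$ be the geodesic from $x_0$ to $wx_0$. It meets each wall in at most one point. Choose a minimal gallery from $1$ to $w$ which crosses the walls in the same order as $\sigma$. Walls met simultaneously are crossed inside the corresponding spherical residue.

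Chambers have bounded diameter, so the last $l$ walls are met at times at least $T-\tau$, where $\tau$ depends only on $l$. Let $m$ be a near wall among them. The function $t\mapsto d(\sigma(t),m)$ is convex, is at most $R'$ at $0$, and vanishes somewhere in $[T-\tau,T]$. Its value at $T-\tau$ is therefore at most $R'\tau/(T-\tau)$, which is at most $1$ if $h_0$ is large. So at most $D'$ of the last $l$ walls are near.

Let $w=w_0,w_1,\dots,w_l$ be the last chambers of this gallery, read backwards. Let $(y_i)$ be a gallery of the same type starting at $y$. By (T2), $\delta^*(x,y_i)=w_i$. If $d(x,x')\leq R$, then (T1) gives $\delta^*(x',y_i)=uw_i$ for some $u$, depending on $i$, with $\ell(u)\leq R$.

The wall between $w_i$ and $w_{i+1}$ separates $w_i$ from $1$. Unless it is near, it also separates $w_i$ from $u\inv$. In that case $\ell(uw_{i+1})<\ell(uw_i)$, and $h(x',y_{i+1})<h(x',y_i)$ by (T2). At each of the at most $D'$ remaining steps, the height increases by at most $1$.
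\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Attach a $2$--cell to the graph $X_+\times X_-$ along each loop of length at most $M$, and do the same for $X_+$. Both graphs are quasi-isometric to CAT(0) spaces, by \cite{Da98}. So we may fix $M\geq4$ such that, in both complexes, a loop of length $r$ bounds a disc diagram of area $O(r^2)$ lying within distance $O(r)$ of the loop. The height of a path or of a diagram is the maximal height of its vertices. Put $e=M+D'+2$.

\smallskip\noindent\textbf{Claim.}
\emph{There are constants $h_0\geq1$ and $C$ with the following property. If a loop of height at most $1$ bounds a diagram of height $H\geq h_0+e$ and area $a$, then it bounds a diagram of height at most $H-1$ and area at most $Ca$.}

\smallskip
Let $j=H-e$. Replace each vertex $(x,y)$ of height greater than $j$ by a vertex $(\bar x,y)$ of height $j$ with $d(x,\bar x)\leq e$. For the other vertices put $\bar x=x$.

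Consider an edge from $(x,y)$ to $(x',y')$. If both ends have height at most $j$, keep it. Otherwise replace it by the path which goes from $(\bar x,y)$ to $(\bar x,y')$, and then inside $X_+\times\{y'\}$ to $(\bar x',y')$. By Lemma~\ref{lem:edges} this can be done at height at most $j+1$, with length bounded in terms of $e$.

The boundary of the diagram is unchanged, and so are the cells of height at most $j$. Consider any other cell, and a vertex $(x,y)$ of it with $h(x,y)>j$. Its boundary has become a loop $\lambda$ based at $(\bar x,y)$, of bounded length and of height at most $j+1$. Let $\lambda_+$ and $\lambda_-$ be the projections of $\lambda$ to $X_+$ and $X_-$, with repetitions deleted. The loop $\lambda_-$ has length at most $M$. The loop $\lambda_+$ bounds a diagram $\Delta$ in $X_+$ of bounded area, contained in a ball of bounded radius $R$ about $x$.

Let $h_0$ be given by Lemma~\ref{lem:cells} for $R$ and $l=R+1$. Since $h(x,y)>j\geq h_0$, that lemma provides a gallery $y=y_0,\dots,y_l$. We fill $\lambda$ in three steps.
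\begin{enumerate}
\item Using the squares of $\lambda_+\times\lambda_-$, homotope $\lambda$ to the concatenation of $\lambda_+\times\{y\}$ and $\{\bar x\}\times\lambda_-$. The second loop bounds a single cell. This takes place at height at most $j+1+M$.
\item Using the squares of $\lambda_+\times(y_0,\dots,y_l)$, homotope $\lambda_+\times\{y\}$ to $\lambda_+\times\{y_l\}$. This takes place at height at most $j+1+M+D'=H-1$.
\item Cap off with $\Delta\times\{y_l\}$, whose height is at most $h(x,y)-l+R\leq H-1$.
\end{enumerate}
The number of cells used is bounded independently of $H$. This proves the claim.

\smallskip
A loop of length $r$ and of height at most $1$ bounds a diagram of area $O(r^2)$ and height $O(r)$. Applying the claim $O(r)$ times, we get a diagram of height at most $h_1=h_0+e$ whose area is at most exponential in $r$.

The subgraph spanned by the vertices of height at most $1$ is connected. Indeed, each of its vertices is equal or adjacent to an opposite pair, and the replacement of vertices and edges described above, with $j=0$, applies to any path between opposite pairs. The group $\Gamma$ acts properly and cocompactly on this subgraph, so it is finitely generated. A relation of length $r$ gives a loop of length $O(r)$ in the subgraph, which we fill as above.

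Finally, fix an opposite pair $o$, and assign to each vertex $p$ of the filling an element $g_p\in\Gamma$ with $d(p,g_po)\leq h_1$. By properness, adjacent vertices give elements at bounded distance in the word metric, and each cell gives a relation of bounded length. Hence every relation of length $r$ is a product of at most exponentially many conjugates of relations of bounded length.
\end{proof}

\end{document}
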